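\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ot}{\,\bar\otimes\,}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\done}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{W$^*$-superrigidity is not preserved by direct products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct countable icc groups $\Gamma_1$ and $\Gamma_2$, each determined up to isomorphism by its von Neumann algebra among all countable groups, such that $\Gamma_1\times\Gamma_2$ is not. We also show that product rigidity fails for full II$_1$ factors: there is an icc group $\Gamma$ such that, for every $k\ge2$, the factor $L(\Gamma^k)$ is full and is the von Neumann algebra of a group that is not virtually a direct product.
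\end{abstract}

\maketitle

\section{Introduction}

The von Neumann algebra $L(\Gamma)$ of a countable group $\Gamma$ is generated by its left regular representation. It is a II$_1$ factor exactly when $\Gamma$ is icc. All amenable icc groups give the same factor \cite{Co76}. At the other extreme, $\Gamma$ is called \emph{W$^*$-superrigid} if every countable group $\Lambda$ with $L(\Lambda)\cong L(\Gamma)$ is isomorphic to $\Gamma$. The first icc examples are due to Ioana, Popa and Vaes \cite{IPV10}, and the first with property (T) to Chifan, Ioana, Osin and Sun \cite{CIOS21}.

Is a direct product of two W$^*$-superrigid icc groups again W$^*$-superrigid? The problem of closure under products is highlighted by Drimbe in \cite{Dr20}. It is usually approached through \emph{product rigidity}: one shows that any group $\Lambda$ with $L(\Lambda)\cong L(\Gamma_1\times\Gamma_2)$ splits as $\Lambda_1\times\Lambda_2$, with $L(\Lambda_i)$ stably isomorphic to $L(\Gamma_i)$. Chifan, de Santiago and Sinclair discovered this phenomenon for hyperbolic groups \cite{CdSS15}. It has since been proved for bi-exact groups \cite{CDD20}, groups with suitable s-malleable deformations \cite{Dr20}, wreath-like products \cite{CDD23} and certain amalgams \cite{CD26}. These results give a positive answer for several known families of W$^*$-superrigid groups.

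Our main result is that the answer is negative in general.

\begin{main}\label{A}
There exist W$^*$-superrigid icc groups $\Gamma_1$ and $\Gamma_2$ such that $\Gamma_1\times\Gamma_2$ is not W$^*$-superrigid.
\end{main}

The two groups belong to the following class. For groups $H<W$, put
\[
\Gamma(W,H)=\{(g_n)_{n\ge1}\in W^{\mathbb N}\mid (g_n)\text{ is eventually constant, with limit in }H\}.
\]
Thus $\Gamma(W,H)=(\bigoplus_{\mathbb N}W)\rtimes H$. Subgroups of infinite products of this kind go back to B.~H.~Neumann \cite{Ne37}. Related constructions in operator algebras appear in \cite[Section 9]{IM19} and \cite{CDI26}.

\medskip
{\bf Class $\mathcal S$.} The group $\Gamma(W,H)$ belongs to Class $\mathcal S$ if there is a finite abelian subgroup $K<W$, normalized by $H$, such that:
\begin{enumerate}
\item $W$ is perfect, has property (T), and is a wreath-like product in $\mathcal{WR}(\mathbb Z,B\curvearrowright I)$, where $B$ is an icc hyperbolic group acting with finite stabilizers.
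\item $H$ is icc, finitely presented and has property (T), and the trivial coset is the only point of $W/KH$ with a finite $H$-orbit.
\item The cohomology group $\mathrm H^1(H,K)$ vanishes.
\end{enumerate}

\begin{main}\label{B}
Every group in Class $\mathcal S$ is icc and W$^*$-superrigid.
\end{main}

The infinite direct sum $\bigoplus_{\mathbb N}W$ is not W$^*$-superrigid, since its factor absorbs the hyperfinite one; see \cite{CU18,AMCFQ26} for the rigidity of such sums. The diagonal copy of $H$ removes this ambiguity. Condition (3), on the other hand, does not pass to products, because $\mathrm H^1(H_1\times H_2,K_1\times K_2)$ contains $\operatorname{Hom}(H_2,K_1^{H_1})$. This is the source of Theorem \ref{A}.

\begin{remark}
We use the definition of W$^*$-superrigidity given above, as in the introductions of \cite{CIOS21,CD26}. In \cite{Dr20} the term has a stronger meaning: every isomorphism $L(\Gamma)^t\to L(\Lambda)$ must have $t=1$ and come from a group isomorphism, a character and a unitary conjugacy. Theorem \ref{A} does not settle the problem for that stronger notion. The factors $L(\Gamma_i)$ have property Gamma, and all the examples in Theorems \ref{A}--\ref{C} are infinitely generated.
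\end{remark}

Central sequences are a familiar cause of tensor decompositions that do not come from the group; see \cite[Remarks 6.3]{CdSS17} for McDuff examples. Our last result shows that product rigidity can fail without them.

\begin{main}\label{C}
There is an icc group $\Gamma$ with the following property. For every $k\ge2$ the factor $L(\Gamma^k)$ is full and isomorphic to $L(\Lambda_k)$, where no finite index subgroup of $\Lambda_k$ is a direct product of two non-trivial groups.
\end{main}

In particular, the theorems of \cite{CdSS15,Dr20}, and the classification of tensor decompositions in \cite{DHI16}, cannot be extended to all full group factors. The group $\Gamma$ is modelled on Vaes' inner amenable group with a full factor \cite{Va09}. The new ingredient is a family of perfect finite groups whose group algebras are almost matrix algebras and whose Cayley graphs are expanders.

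\medskip
{\bf Outline of the proof of Theorem \ref{B}.} Suppose that $L(\Gamma(W,H))=L(\Lambda)$. Using the comultiplication of \cite{PV09}, we split off the coordinate subgroups one at a time. This gives homomorphisms $\rho_n:\Lambda\to W$. The unitaries that align the successive coordinates need not converge, so $\Lambda$ could still be larger than these coordinates indicate.

A spectral gap argument for $H$ then shows that, after conjugating each $\rho_n$, every sequence $(\rho_n(\lambda))_n$ is eventually constant modulo $K$. Next, property (T) gives a single partial isometry, with support of trace greater than $8/9$, that compares $\bigcap_n\rho_n^{-1}(K)$ with $\bigoplus_{\mathbb N}K$. A trace estimate forces these groups to be equal. The only remaining freedom is a sequence of classes in $\mathrm H^1(H,K)$.

\medskip
{\bf Organization of the paper.} Section 2 collects the results that we quote. Section 3 constructs the groups. In Section 4 we recover the coordinate subgroups, and Section 5 contains the proofs of the main results.

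\section{Preliminaries}

\subsection{Terminology}
Groups are countable, except for unitary groups and unrestricted products, and icc groups are infinite. If $M=L(\Gamma)=L(\Lambda)$, the two families of canonical unitaries are $(u_\gamma)$ and $(v_\lambda)$. We define $\Delta:M\to M\ot M$ by $\Delta(v_\lambda)=v_\lambda\otimes v_\lambda$. As $\Lambda$ is icc, $\Delta(M)'\cap(M\ot M)=\mathbb C1$.

A subalgebra is \emph{Kazhdan} if it is generated by a homomorphic image of a property (T) group in its unitary group. A II$_1$ factor is \emph{full} if it does not have property Gamma.

For $Q\subset M$, the basic construction $\langle M,e_Q\rangle$ is the commutant of the right action of $Q$ on $L^2(M)$. Its trace $\Tr$ gives the dimensions of right $Q$-submodules. Each submodule has a \emph{basis}: a family $(m_i)$ that generates it and satisfies $E_Q(m_i^*m_j)=\delta_{ij}p_i$ for projections $p_i\in Q$. Its dimension is then $\sum_i\tau(p_i)$.

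\subsection{Intertwining-by-bimodules}
We write $P\prec Q$ if a corner of $P$ embeds into $Q$ inside the ambient algebra $M$. By Popa's criterion \cite{Po03}, for any group $\mathcal G$ of unitaries generating $P$, we have $P\nprec Q$ if and only if some sequence $x_j\in\mathcal G$ satisfies $\|E_Q(ax_jb)\|_2\to0$ for all $a,b\in M$.

We write $P\prec^sQ$ if $Pz\prec Q$ for every non-zero projection $z\in P'\cap M$. Both relations persist when the ambient algebra is enlarged, and when all three algebras are tensored with a fixed one.

\begin{lemma}\label{facts}
Let $P,Q,R\subset M$ be von Neumann subalgebras.
\begin{enumerate}
\item There is a projection $z\in\mathcal N_M(P)'\cap M$ with $Pz\prec^sQ$ and $P(1-z)\nprec Q$.
\item If $P\prec Q$ and $Q\prec^sR$, then $P\prec R$. If moreover $P\prec^sQ$, then $P\prec^sR$.
\item If $P\prec Q$, then $Q'\cap M\prec P'\cap M$.
\item Let $M=L(G)$ and $G_1,G_2<G$, with $G_2$ normal. If $P\prec^sL(G_i)$ for $i=1,2$, then $P\prec^sL(G_1\cap G_2)$.
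\item Let $P$ be Kazhdan. If $P$ is amenable relative to $Q$, then $P\prec Q$. If $P\prec\bigvee_kQ_k$ for an increasing sequence $(Q_k)$, then $P\prec Q_k$ for some $k$.
\item Let $M=Q\ot R$, with $P,Q,R$ II$_1$ factors. If $P\prec Q$ and $P'\cap M$ is a factor, then $uPu^*\subset Q^t$ for some unitary $u$ and some decomposition $M=Q^t\ot R^{1/t}$.
\end{enumerate}
\end{lemma}

Parts (1)--(4) are in \cite[Lemmas 2.4 and 2.8]{DHI16} and \cite[Lemmas 3.5 and 3.7]{Va08}. Part (5) is the standard application of property (T) to the conjugation action on the $L^2$-space of a basic construction. Part (6) is \cite[Proposition 12]{OP03}.

\subsection{Four rigidity theorems}

\begin{theorem}[\cite{PV12}]\label{solid}
Let $\delta:G\to B$ be a homomorphism to a hyperbolic group. Let $D_1,D_2\subset L(G)$ be commuting subalgebras, with $D_2$ Kazhdan. Then $D_i\prec L(\ker\delta)$ for some $i\in\{1,2\}$.
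\end{theorem}

To obtain this form, define $\theta:L(G)\to L(G)\ot L(B)$ by $\theta(u_g)=u_g\otimes u_{\delta(g)}$. By \cite{PV12} (see \cite[Lemma 5.2]{KV15}), either $\theta(D_1)\prec L(G)\otimes1$, or $\theta(D_2)$ is amenable relative to $L(G)\otimes1$. By Lemma \ref{facts}(5), $\theta(D_i)\prec L(G)\otimes1$ for some $i$. Popa's criterion then gives $D_i\prec L(\ker\delta)$, as in \cite[Section 3]{CIK13}.

\begin{theorem}[{\cite{Io11}; see \cite[Theorem 4.1]{DHI16}}]\label{ultra}
Let $M=L(\Lambda)$ be a factor, and let $D,Q\subset M$ satisfy $\Delta(D)\prec M\ot Q$. Then there are decreasing subgroups $\Sigma_k<\Lambda$ such that $D\prec L(\Sigma_k)$ for all $k$ and $Q'\cap M\prec L(\bigcup_kC_\Lambda(\Sigma_k))$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 6.1]{DHI16}}]\label{DHI}
Let $L(\Lambda)=P_1\ot P_2$, with $P_1,P_2$ II$_1$ factors. Suppose that subgroups $\Sigma_i<\Lambda$ satisfy $P_i\prec^sL(\Sigma_i)$ and $L(\Sigma_i)\prec^sP_i$ for $i=1,2$. Then $\Lambda=\Lambda_1\times\Lambda_2$ and, up to unitary conjugacy, $L(\Lambda_1)=P_1^t$ and $L(\Lambda_2)=P_2^{1/t}$ for some $t>0$.
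\end{theorem}

A group $W$ is in $\mathcal{WR}(\mathbb Z,B\curvearrowright I)$ if it has a normal subgroup $A=\bigoplus_I\mathbb Z$, with $W/A=B$, whose summands are permuted according to $B\curvearrowright I$.

\begin{theorem}[{\cite[Theorem 1.3]{CIOS21}}]\label{CIOS}
A group $W$ as in condition (1) of Class $\mathcal S$ is icc. If $\theta:L(W)^t\to L(W')$ is an isomorphism, then $t=1$ and $\theta(u_g)=wv_{\delta(g)}w^*$ for a unitary $w$ and an isomorphism $\delta:W\to W'$.
\end{theorem}

No character appears here because $W$ is perfect.

\section{Two constructions of groups}

\subsection{Class $\mathcal S$}
Let $\Gamma=\Gamma(W,H)\in\mathcal S$. We write $\pi_n:\Gamma\to W$ for the coordinate maps and $W_n$ for the coordinate subgroups, and we identify $H$ with the constant sequences. Put $\Gamma_{>m}=\bigcap_{n\le m}\ker\pi_n$. Then
\[
\Gamma=W^m\times\Gamma_{>m}\qquad\text{and}\qquad\Gamma_{>m}\cong\Gamma.
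\]
The component of $h\in H$ in $\Gamma_{>m}$ is denoted by $h_{>m}$. Since $W$ is icc, so is $\Gamma$, and $L(\bigoplus_nW_n)'\cap L(\Gamma)=\mathbb C1$.

Put $J=KH$. Since $H$ is icc, $K\cap H=1$ and $J/K=H$. Let $D_m<J^m$ consist of the tuples whose entries agree modulo $K$.

\begin{lemma}\label{orbits}
Every element of $W$ with a finite $H$-conjugacy class lies in $K$. The trivial coset is the only point of $W^m/D_m$ with a finite orbit under the diagonal action of $H$. The group $W$ is directly indecomposable.
\end{lemma}

{\it Proof.} If $g$ has a finite $H$-conjugacy class, then $gJ$ has a finite orbit. Hence $g\in J$, and its image in $H$ is trivial because $H$ is icc.

Likewise, a point of $W^m/D_m$ with a finite orbit lies in $J^m/D_m$. This $H$-set is $H^{m-1}$ with the conjugation action, so the point is the trivial coset.

If $W=W'\times W''$, then one factor has trivial image in the icc hyperbolic group $B$. That factor is abelian, hence central, hence trivial. \done

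\begin{proposition}\label{exist}
Let $H$ be an icc hyperbolic group with property (T), acting on a finite abelian group $K$. Then $K\rtimes H$ embeds in a group $W$ so that conditions (1) and (2) of Class $\mathcal S$ hold.
\end{proposition}

{\it Proof.} Let $T$ be a perfect icc hyperbolic group with property (T). To get one, take a common non-elementary hyperbolic quotient of $H$ and $A_5*A_5$ \cite{Ol93,AMO07}, and divide by its maximal finite normal subgroup.

Put $J=K\rtimes H$. The group $J*T$ is hyperbolic relative to $J$, and $T$ is a suitable subgroup in the sense of \cite{Os10}. Apply \cite[Theorem 2.4]{Os10} to a finite generating set of $J$. We obtain a quotient $G$ onto which $T$ surjects and in which $J$ embeds. Moreover, $G$ is hyperbolic relative to $J$ and is a suitable subgroup of itself. Thus $G$ is hyperbolic, icc and perfect, has property (T), and contains an element $g$ of infinite order that is not conjugate into $J$. By \cite{Os06}, $G$ is hyperbolic relative to $\{J,E(g)\}$, where $E(g)$ is the maximal virtually cyclic subgroup containing $g$.

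For a large and sufficiently divisible $k$, let $N$ be the normal closure of $g^k$. Put $B=G/N$ and $W=G/[N,N]$. By \cite[Theorem 2.6]{CIOS21}, condition (1) holds. By the Dehn filling theorem \cite[Theorem 1.1]{Os07}, $J$ embeds in $B$ as a peripheral subgroup, so it is almost malnormal in $B$.

Suppose that a point of $W/J$ has a finite $H$-orbit. By almost malnormality it has the form $aJ$ with $a\in A=N/[N,N]$. Since $A\cap J=1$, a finite index subgroup of $H$ commutes with $a$, and so preserves its finite support in $I$. The stabilizers of $B\curvearrowright I$ are finite, so $a=1$. \done

\subsection{Finite groups with one dominant representation}
This subsection is needed only for Theorem \ref{C}. A finite group with a twisted group algebra that is a matrix algebra is solvable \cite{HI82}. We need non-solvable groups that come close to this. The proof of expansion follows the scheme of \cite{ALW01} for semidirect products.

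\begin{proposition}\label{finite}
Let $\Sigma$ be the free group on a set $S$ of five elements. There is $c>0$ such that for every prime $p\ge11$ there are a finite group $K_p$ and a homomorphism $\kappa_p:\Sigma\to K_p$ with the following properties.
\begin{enumerate}
\item $K_p$ has an irreducible representation of dimension $d$, where $d^2=(1-p^{-2})|K_p|$.
\item In any unitary representation of $K_p$ without non-zero invariant vectors,
$\sum_{s\in S}\|\kappa_p(s)\xi-\xi\|^2\ge c\|\xi\|^2$ for all $\xi$.
\item Every non-trivial representation of $K_p$ has dimension at least $(p-1)/2$.
\end{enumerate}
In particular, $\kappa_p$ is onto, $K_p$ has trivial center, and its proper subgroups have index at least $(p-1)/2$.
\end{proposition}

{\it Proof.} Let $G=\mathrm{SL}_2(\mathbb F_p)$ and $U=\mathbb F_p^2$. Let $S_j$ be the $G$-module of homogeneous polynomials of degree $j$ on $U$.

{\bf A cocycle.} Let $\mathcal F$ be the space of functions $f:U\setminus\{0\}\to\mathbb F_p$ with $f(tx)=t^{-2}f(x)$. It has dimension $p+1$ and contains $S_{p-3}$. The map
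\[
\mathcal F\to\operatorname{Sym}^2U,\qquad f\mapsto\sum_{[x]\in\mathbb P(U)}f(x)x^2
\]
is onto. It vanishes on $S_{p-3}$, because a polynomial of degree $p-1$ sums to zero over $U$. By counting dimensions, its kernel is $S_{p-3}$.

Consider the maps $y:U\setminus\{0\}\to U$ with $\det(x,y(x))=1$ and $y(tx)=t^{-1}y(x)$. Any two differ by $f(x)x$ with $f\in\mathcal F$. So we can choose one with $\sum_{[x]}x\cdot y(x)=0$ in $\operatorname{Sym}^2U$. Its translates have the same property. Hence
\[
gy(g^{-1}x)-y(x)=c_g(x)x
\]
defines a cocycle $g\mapsto c_g\in S_{p-3}$. If $g\ne1$ fixes $x\ne0$, then it moves $y(x)$, so $c_g(x)\ne0$.

{\bf The group.} Let $L=S_{p-5}\rtimes G$ act linearly on $Y=U\oplus S_{p-4}$ by
\[
g(x,a)=(gx,\ ga+\partial_{gx}c_g),\qquad b(x,a)=(x,\ a+\det(x,\cdot)\,b),
\]
for $g\in G$ and $b\in S_{p-5}$. Here $\partial_x$ is the directional derivative.

Suppose that $bg$ fixes $(x,0)$, with $x\ne0$. Then $gx=x$ and $\partial_xc_g+\det(x,\cdot)b=0$. Evaluating at $x$ gives $(p-3)c_g(x)=0$. So $g=1$, and then $b=0$. Thus $L$ has a free orbit in $Y$, and $K_p=\widehat Y\rtimes L$ has an irreducible representation of dimension $|L|$. Since $|L|=(p^2-1)p^{p-3}$ and $|Y|=p^{p-1}$, this proves (1).

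{\bf Expansion.} Let $j\in\{1,p-4,p-5\}$. Write $j=a+b$ with $b-a\in\{1,2\}$, and put $w_j=e_1^ae_2^b\in\operatorname{Sym}^jU$. We claim that every non-zero linear functional $\ell$ on $\operatorname{Sym}^jU$ satisfies
\begin{equation}\label{bias}
\Big|\frac1{|G|}\sum_{g\in G}\exp\big(2\pi i\,\ell(gw_j)/p\big)\Big|\le\frac56 .
\end{equation}
If $x,x'$ is a basis of $U$, every monomial of degree $j$ in $x,x'$ is divisible by $x^a$ or by $(x')^a$. So $\ell$ vanishes on $x^a\operatorname{Sym}^bU$ for at most one line $[x]$. For any other $x$, and for $\det(x,x')=1$, the function $s\mapsto\ell(x^a(x'+sx)^b)$ is a non-zero polynomial of degree at most $b<p/2$. Hence $\ell(gw_j)\ne0$ for at least a third of all $g$.

Multiplying $g$ on the right by $\operatorname{diag}(t^{-1},t)$ multiplies $\ell(gw_j)$ by $t^{b-a}$. When $\ell(gw_j)\ne0$, the Gauss sum bound shows that the average over $t$ has modulus at most $(\sqrt p+1)/(p-1)\le1/2$. This proves \eqref{bias}.

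The subgroup $\widehat U<\widehat Y$ is normal in $K_p$, and
$K_p/\widehat U=(\widehat{S_{p-4}}\oplus S_{p-5})\rtimes G$.
The three $G$-modules $\widehat U$, $\widehat{S_{p-4}}$ and $S_{p-5}$ are isomorphic to $\operatorname{Sym}^jU$ for the three values of $j$. Let $\kappa_p$ send two generators to the standard elementary matrices in $G$, and the other three to lifts of the vectors $w_j$.

Consider a non-trivial irreducible representation of $K_p$, and a unit vector $\xi$ that is $\varepsilon$-invariant under $\kappa_p(S)$. By Selberg's theorem \cite[Section 4.4]{Lu94}, $\xi$ is $C\varepsilon$-invariant under all of $G$, for an absolute constant $C$. If the representation factors through $G$, this gives $C\varepsilon\ge1$.

Otherwise, take the first of the three modules that acts non-trivially. It has no non-zero invariant vector. By \eqref{bias}, the average of the operators $gw_jg^{-1}$ has norm at most $5/6$. Hence $(2C+1)\varepsilon\ge1/6$. This proves (2).

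The same norm bound shows that $G$ acts non-trivially in every non-trivial irreducible representation of $K_p$. So (3) follows from Frobenius' lower bound for the representations of $G$. \done

\section{From tensor factors to direct factors}

The method of this section comes from \cite{CdSS15,DHI16,CU18,Dr20}. In contrast with the finite products treated there, the complementary factor here is not full.

\begin{proposition}\label{split}
Let $\Gamma=\Gamma(W,H)\in\mathcal S$ and $M=L(\Gamma)=L(\Lambda)$. Then there are a decomposition $\Lambda=W'\times\Lambda'$, an isomorphism $\delta:W_1\to W'$ and a unitary $w\in M$ such that $wu_gw^*=v_{\delta(g)}$ for all $g\in W_1$.
\end{proposition}

{\it Proof.} Put
\[
P_n=L(W_n),\quad Q_n=L(\ker\pi_n),\quad\widetilde Q_n=L(\pi_n^{-1}(A)),\quad\mathcal C_n=\Delta(P_n)'\cap(M\ot M).
\]
Thus $M=P_n\ot Q_n$ and $\Delta(Q_n)\subset\mathcal C_n$. The normalizer of each of $\Delta(P_n)$, $\Delta(Q_n)$ and $\mathcal C_n$ generates an algebra containing $\Delta(M)$. For these algebras, $\prec$ therefore implies $\prec^s$, by Lemma \ref{facts}(1).

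The algebras $M_m=L(W^m\times H_{>m})$ increase to $M$. So for each $n$ there is $m\ge n$ with
\begin{equation}\label{Mm}
\Delta(P_n)\prec^sM\ot M_m .
\end{equation}
The abelian algebra $L(A)$ is generated by an increasing sequence of finite dimensional subalgebras. By Lemma \ref{facts}(5),
\begin{equation}\label{tilde}
\Delta(P_n)\prec M\ot\widetilde Q_k\quad\Longrightarrow\quad\Delta(P_n)\prec M\ot Q_k .
\end{equation}
Theorem \ref{solid}, applied to $G=\Gamma\times\Gamma$, now gives for all $n$ and $k$ that
\begin{equation}\label{dich}
\Delta(P_n)\prec M\ot Q_k\qquad\text{or}\qquad\mathcal C_n\prec M\ot\widetilde Q_k .
\end{equation}

{\bf Claim 1.} $\mathcal C_n\prec^sM\ot\widetilde Q_n$ for every $n$.

Suppose that $\Delta(P_n)\prec M\ot Q_k$ for all $k\le m+1$. Then \eqref{Mm} and Lemma \ref{facts}(4) give $\Delta(P_n)\prec M\otimes1$. This is impossible because $P_n$ is diffuse \cite[Proposition 7.2]{IPV10}. So we can fix $k$ with $\Delta(P_n)\nprec M\ot Q_k$. By \eqref{dich}, $\Delta(Q_n)\prec^sM\ot\widetilde Q_k$.

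If the claim fails, then \eqref{dich} gives $\Delta(P_n)\prec M\ot Q_n$. Applying $\id\otimes\Delta$, we get
\[
(\Delta\otimes\id)\Delta(P_n)=(\id\otimes\Delta)\Delta(P_n)\prec M\ot\Delta(Q_n)\prec^sM\ot M\ot\widetilde Q_k .
\]
A sequence witnessing $\Delta(P_n)\nprec M\ot\widetilde Q_k$ would be sent by $\Delta\otimes\id$ to a sequence contradicting this. Hence $\Delta(P_n)\prec M\ot\widetilde Q_k$. By \eqref{tilde}, this contradicts the choice of $k$.

{\bf Claim 2.} $\Delta(P_1)\prec^sP_1\ot P_1$.

For $k\ne1$ we have $\Delta(P_1)\subset\mathcal C_k$. Claim 1 and \eqref{tilde} give $\Delta(P_1)\prec^sM\ot Q_k$. Intersecting these relations for $2\le k\le m+1$ with \eqref{Mm} yields $\Delta(P_1)\prec^sM\ot P_1$. Since $\Delta$ is invariant under the flip, also $\Delta(P_1)\prec^sP_1\ot M$. Now apply Lemma \ref{facts}(4) again.

{\bf Claim 3.} $\Delta(Q_1)\prec^sQ_1\ot Q_1$.

Put $\mathcal P=P_1\ot P_1$ and $\mathcal Q=Q_1\ot Q_1$. The center of $\mathcal C_1$ commutes with $\Delta(M)$, so $\mathcal C_1$ is a factor. By Claim 2 and Lemma \ref{facts}(6), $\mathcal C_1$ is unitarily conjugate to $D\ot\mathcal Q^{1/t}$ for a subfactor $D\subset\mathcal P^t$.

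Claim 1, the flip and Lemma \ref{facts}(4) give $\mathcal C_1\prec L(A\times A)\ot\mathcal Q$. By Popa's criterion, a corner of $D$ embeds into the abelian algebra $L(A\times A)$. So the factor $D$ is finite dimensional. Hence $\mathcal C_1\prec\mathcal Q$, and the claim follows.

\medskip
Apply Theorem \ref{ultra} with $D=Q=Q_1$, followed by Lemma \ref{facts}(5). We obtain commuting subgroups $\Sigma,C<\Lambda$ with $Q_1\prec L(\Sigma)$ and $P_1\prec L(C)$. Both relations are strong, because $P_1$ and $Q_1$ are regular. Passing to commutants gives $L(C)\prec P_1$ and $L(\Sigma)\prec Q_1$. We show that these are strong as well.

Choose $z\ne0$ as in Lemma \ref{facts}(1), with $L(C)z\prec^sP_1$ and $L(C)(1-z)\nprec P_1$. By Claim 2,
\[
\Delta(L(C))\Delta(z)\prec^s\Delta(P_1)\prec^sM\ot P_1 .
\]
On the other hand, $\Delta(v_\lambda)=v_\lambda\otimes v_\lambda$. Popa's criterion for the group $\{v_\lambda(1-z)\mid\lambda\in C\}$ therefore gives
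\[
\Delta(L(C))\big(1\otimes(1-z)\big)\nprec M\ot P_1 .
\]
Both $\Delta(z)$ and $1\otimes(1-z)$ commute with $\Delta(L(C))$, so they must be orthogonal. Applying $\tau\otimes\id$ to $\Delta(z)\le1\otimes z$ gives $\tau(z)1\le z$. Thus $z=1$. The same argument, using Claim 3, shows that $L(\Sigma)\prec^sQ_1$.

By Theorem \ref{DHI}, $\Lambda=W'\times\Lambda'$ with $L(W')$ unitarily conjugate to an amplification of $P_1$. Theorem \ref{CIOS} finishes the proof. \done

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{B}}
Let $\Gamma=\Gamma(W,H)\in\mathcal S$ and $M=L(\Gamma)=L(\Lambda)$. Since $\Gamma_{>m}\cong\Gamma$, Proposition \ref{split} can be iterated. We obtain decompositions
\[
\Lambda=W^m\times\Lambda_{>m},\qquad\Lambda_{>m}=W\times\Lambda_{>m+1},
\]
and unitaries $w_m\in M$, with $w_{m+1}w_m^*\in L(\Lambda_{>m})$, such that
\begin{equation}\label{align}
w_mu_gw_m^*=v_g\quad(g\in W^m),\qquad w_mL(\Gamma_{>m})w_m^*=L(\Lambda_{>m}).
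\end{equation}
Let $\rho_n:\Lambda\to W$ be the projection onto the $n$-th copy of $W$. We may compose each $\rho_n$ with an inner automorphism of $W$, since this only multiplies the $w_m$ by group elements.

\begin{lemma}\label{fixed}
Let $X$ be a $(W\times W)$-set on which the diagonal copy of $H$ fixes a point $x_0$ and has no other finite orbit. For $n\ne n'$, let $\Lambda$ act on $X$ through $(\rho_n,\rho_{n'})$.
\begin{enumerate}
\item Some finite set $S\subset\Lambda$ has at most one fixed point in each of these actions.
\item Every finite subset of $\Lambda$ has a fixed point once $n$ and $n'$ are large enough.
\end{enumerate}
\end{lemma}

{\it Proof.} For a $(W\times W)$-set $Y$, let $\Phi^\Lambda,\Phi^\Gamma:M\to M\ot\mathbb B(\ell^2Y)$ be the normal homomorphisms given by
\[
\Phi^\Lambda(v_\lambda)=v_\lambda\otimes(\rho_n(\lambda),\rho_{n'}(\lambda)),\qquad
\Phi^\Gamma(u_\gamma)=u_\gamma\otimes(\pi_n(\gamma),\pi_{n'}(\gamma)).
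\]
Together with right multiplication on $L^2(M)$, each makes $L^2(M)\otimes\ell^2Y$ an $M$-bimodule. For $m\ge n,n'$, \eqref{align} gives $\Phi^\Lambda\circ\Ad w_m=\Ad(w_m\otimes1)\circ\Phi^\Gamma$. So $\Phi^\Lambda$ and $\Phi^\Gamma$ are unitarily conjugate, and the two bimodules are isomorphic. In either one, a unit vector of the form $\zeta=1\otimes\eta$ satisfies $\|a\zeta\|=\|\zeta a\|=\|a\|_2$ for all $a\in M$.

Take $Y$ to be the set of pairs of distinct points of $X$. Then $H$ has no finite orbit on $Y$. In the bimodule given by $\Phi^\Gamma$, conjugation by the $u_h$ permutes a basis with infinite orbits, so there is no non-zero central vector. By property (T), there are a finite set $S_H\subset H$ and $\varepsilon>0$ such that
\[
\max_{h\in S_H}\|u_h\zeta-\zeta u_h\|\ge\varepsilon\|\zeta\|
\]
in either bimodule. Approximate each $u_h$, $h\in S_H$, within $\varepsilon/4$ in $\|\cdot\|_2$ by an element of $\mathbb C[\Lambda]$. Taking $\zeta=1\otimes\eta$ in the bimodule given by $\Phi^\Lambda$, we find a finite set $S\subset\Lambda$ and $c>0$, independent of $n$ and $n'$, such that
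\begin{equation}\label{gap}
\max_{\lambda\in S}\|\lambda\eta-\eta\|\ge c\|\eta\|\qquad(\eta\in\ell^2Y).
\end{equation}
In particular, $S$ has no fixed point in $Y$. This proves (1).

Now use $X$ in place of $Y$. In the bimodule given by $\Phi^\Gamma$, the vector $1\otimes\delta_{x_0}$ commutes with $L(W^m\times H_{>m})$ once $n,n'>m$. So it asymptotically commutes with every element of $M$. Write its image in the other bimodule as $\sum_x\xi_x\otimes\delta_x$, and put $\eta(x)=\|\xi_x\|_2$. The unit vectors $\eta\in\ell^2X$ are then asymptotically $\Lambda$-invariant as $n,n'\to\infty$.

By \eqref{gap}, the restriction of $\eta\otimes\eta$ to $Y$ tends to zero. Hence $\sum_x\eta(x)^4\to1$, so $\eta$ concentrates at a single point. Any given $\lambda\in\Lambda$ eventually fixes that point. \done

{\bf Step 1. The coordinates are eventually constant modulo $K$.}
By Lemma \ref{orbits}, Lemma \ref{fixed} applies to $W/J$, with the second copy of $W$ acting trivially, and to $W^2/D_2$. Choose $S$ that works for both.

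For large $n$, the set $\rho_n(S)$ fixes a unique point of $W/J$. After conjugating $\rho_n$, this point is the trivial coset. Applying Lemma \ref{fixed}(2) to $S\cup\{\lambda\}$ shows that every $\lambda\in\Lambda$ satisfies $\rho_n(\lambda)\in J$ for large $n$.

Choose $n_0$ so that $\rho_n(S)\subset J$ for $n\ge n_0$, and so that $S$ has a fixed point in $W^2/D_2$ for all distinct $n,n'\ge n_0$. By uniqueness in $W/J$, this point lies in $J^2/D_2$. Take $n'=n_0$ and conjugate each $\rho_n$, $n>n_0$, by a suitable element of $H$. We may then assume that $\rho_n$ and $\rho_{n_0}$ agree modulo $K$ on $S$.

Now the unique fixed point of $S$ in $W^2/D_2$ is the trivial coset, for all distinct $n,n'\ge n_0$. So each $\lambda$ fixes this coset when $n$ and $n'$ are large. In other words, there is a homomorphism $\psi:\Lambda\to H$ such that
\[
\rho_n(\lambda)\in K\psi(\lambda)\qquad\text{for every $\lambda\in\Lambda$ and all large $n$.}
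\]
Put
\[
\Xi_{>m}=\{\lambda\in\Lambda_{>m}\mid\rho_n(\lambda)\in K\psi(\lambda)\text{ for all }n>m\}
\]
and $\Xi=\Xi_{>0}$, where $\Lambda_{>0}=\Lambda$. The groups $W^m\times\Xi_{>m}$ increase to $\Lambda$. Also $\Lambda=(\bigoplus_{\mathbb N}W)\,\Xi$.

\medskip
{\bf Step 2. An invariant module of dimension greater than $8/9$.}
Let $e_m$ be the Jones projection of $L(W^m\times\Xi_{>m})$. Then $\|u_he_mu_h^*-e_m\|_{2,\Tr}\to0$ for every $h\in H$. Let $T$ be the element of minimal norm in the closed convex hull of $\{u_he_mu_h^*\mid h\in H\}$. It commutes with all $u_h$, and $0\le T\le1$ and $\Tr(T)\le1$. By property (T), $\|T-e_m\|_{2,\Tr}\to0$. Fix $m$ so large that $\Tr(T)>8/9$.

The basic construction equals $L(W^m)\ot\langle L(\Lambda_{>m}),e_{L(\Xi_{>m})}\rangle$, and
\[
w_mu_hw_m^*=v_{(h,\dots,h)}\otimes w_mu_{h_{>m}}w_m^* .
\]
Therefore $(\tau\otimes\id)(w_mTw_m^*)$ commutes with every $w_mu_{h_{>m}}w_m^*$. One of its spectral projections has finite trace greater than $8/9$.

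Since $\Gamma\cong W^m\times\Gamma$, it suffices to prove that $\Lambda_{>m}\cong\Gamma$. So we replace $(\Gamma,\Lambda)$ by $(\Gamma_{>m},\Lambda_{>m})$, identify their algebras through $\Ad w_m$, and renumber the coordinates. After one more unitary conjugation we may assume that $w_1=1$. Then every $w_m$ lies in $L(\Lambda_{>1})$, and there is a projection
\[
f\in\langle M,e_{L(\Xi)}\rangle,\qquad 8/9<\Tr(f)<\infty,\qquad u_hfu_h^*=f\quad(h\in H).
\]
Put $\mathcal V=f\ell^2(\Lambda)$.

\medskip
{\bf Step 3. The support of $\mathcal V$.}
Write $\rho_{\le m}=(\rho_1,\dots,\rho_m)$. For $x\in W^m/D_m$, let $\Pi_x$ be the projection onto $\ell^2(\rho_{\le m}^{-1}(x))$. It belongs to $\langle M,e_{L(\Xi)}\rangle$, because $\rho_{\le m}(\Xi)\subset D_m$. The unitary $w_mu_hw_m^*$ conjugates $\Pi_x$ to $\Pi_{hx}$. So the summable function $x\mapsto\Tr(w_mfw_m^*\Pi_x)$ is $H$-invariant. By Lemma \ref{orbits},
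\begin{equation}\label{supp}
w_m\mathcal V\subset\ell^2(\rho_{\le m}^{-1}(D_m))\qquad(m\ge1).
\end{equation}

Next, $L^2\langle M,e_{L(\Xi)}\rangle=\bigoplus_{g\in W}\mathcal L_g$, where $\mathcal L_g$ is the closed span of the operators $v_\lambda e_{L(\Xi)}v_\mu^*$ with $\rho_1(\lambda\mu^{-1})=g$. As $w_1=1$, we have $u_h\mathcal L_gu_h^*=\mathcal L_{hgh^{-1}}$. Lemma \ref{orbits} gives $f\in\bigoplus_{g\in K}\mathcal L_g$. So $f$ preserves each space $\ell^2(\rho_1^{-1}(Kb))$. Together with \eqref{supp} for $m=1$, this shows that
\[
\mathcal V=\bigoplus_{b\in H}\mathcal V_b,\qquad\text{where}\quad\mathcal V_b=\mathcal V\cap\ell^2(\rho_1^{-1}(Kb)).
\]
We have $u_h\mathcal V_b=\mathcal V_{hb}$, so every $\mathcal V_b$ is non-zero. Since $w_m\in L(\Lambda_{>1})$, \eqref{supp} gives
\begin{equation}\label{graded}
w_m\mathcal V_b\subset\mathbb C[K^m]\,v_{(b,\dots,b)}\otimes\ell^2(\Lambda_{>m})\qquad(m\ge1,\ b\in H).
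\end{equation}

We deduce that $\psi$ is onto. Take non-zero $\xi\in\mathcal V_1$ and $\eta\in\mathcal V_b$. Since $L(\bigoplus_nW_n)'\cap M=\mathbb C1$, there is $g\in\bigoplus_nW_n$ with $\xi^*u_g\eta\ne0$ in $L^1(M)$. For all large $m$, this element equals $(w_m\xi)^*v_g(w_m\eta)$. By \eqref{graded}, any $\lambda$ in its Fourier support satisfies $\rho_n(\lambda)\in Kb$ whenever $g_n=1$. Hence $\psi(\lambda)=b$.

Put $\Theta=\Xi\cap\ker\psi=\bigcap_n\rho_n^{-1}(K)$. For $\lambda\in\Xi$ we have $\mathcal V_1v_\lambda=\mathcal V_{\psi(\lambda)}$, and $\psi(\Xi)=H$. So a basis $(m_i)$ of the right $L(\Theta)$-module $\mathcal V_1$ is also a basis of $\mathcal V$ over $L(\Xi)$. The projections $p_i=E_{L(\Theta)}(m_i^*m_i)$ therefore satisfy
\[
\sum_i\tau(p_i)=\Tr(f)>8/9 .
\]

{\bf Step 4. $\Theta=\bigoplus_{\mathbb N}K$.}
By \eqref{graded}, the element $m_i^*m_j=(w_mm_i)^*(w_mm_j)$ has Fourier support in $\Theta$. Thus $m_i^*m_j=\delta_{ij}p_i$. So the $m_i$ are partial isometries in $M$ with orthogonal ranges.

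Let $\mathcal A\subset L(\Gamma)$ and $\mathcal B\subset L(\Lambda)$ be the two copies of the abelian algebra $L(\bigoplus_{\mathbb N}K)$. Let $\beta:\mathcal A\to\mathcal B$ be the isomorphism $u_k\mapsto v_k$. For $k\in K^m$, \eqref{align} and \eqref{graded} give
$w_mu_km_i=v_kw_mm_i=w_mm_iv_k$. Hence
\begin{equation}\label{beta}
am_i=m_i\beta(a)\qquad(a\in\mathcal A).
\end{equation}
For $y\in L(\Theta)$, \eqref{graded} shows that $w_mm_iym_j^*w_m^*\in\mathbb C[K^m]\otimes L(\Lambda_{>m})$. So $m_iym_j^*\in\mathbb C[K^m]\otimes L(\Gamma_{>m})$ for every $m$. An element of $\Gamma$ with all coordinates in $K$ has finite support, because $K\cap H=1$. Therefore
\begin{equation}\label{inA}
m_iL(\Theta)m_j^*\subset\mathcal A .
\end{equation}

In particular, the $r_i=m_im_i^*$ are orthogonal projections in $\mathcal A$. For $i\ne j$ we get $m_im_j^*=r_i(m_im_j^*)r_j=0$, since $\mathcal A$ is abelian. So the $p_i$ are orthogonal too. Thus $V=\sum_im_i$ is a partial isometry, and $p=V^*V$ has trace greater than $8/9$.

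Let $\lambda\in\Theta$. By \eqref{inA}, $a=Vv_\lambda V^*$ is a contraction in $\mathcal A$. By \eqref{beta}, $pv_\lambda p=V^*aV=p\beta(a)$. Hence
\[
\|v_\lambda-\beta(a)\|_2\le\|v_\lambda-pv_\lambda p\|_2+\|(1-p)\beta(a)\|_2\le3\|1-p\|_2<1 .
\]
So $v_\lambda$ is not orthogonal to $\mathcal B$. This means that $\lambda\in\bigoplus_{\mathbb N}K$.

\medskip
{\bf Step 5. Conclusion.}
By Step 4, the homomorphism $\rho=(\rho_n)_n:\Lambda\to W^{\mathbb N}$ is injective and $\ker\psi=\bigoplus_{\mathbb N}W$. Fix a finite presentation of $H$, and lift each generator $s$ to $\lambda_s\in\Xi$. The relators, evaluated at these lifts, lie in $\Theta=\bigoplus_{\mathbb N}K$.

For all large $n$, the assignment $s\mapsto\rho_n(\lambda_s)$ therefore extends to a homomorphic section of $J\to H$. Since $\mathrm H^1(H,K)=0$, there is $k_n\in K$ with $k_n\rho_n(\lambda_s)k_n^{-1}=s$ for every generator $s$. Conjugation by $(k_n)_n$ carries $\rho(\Lambda)$ onto the group generated by $\bigoplus_{\mathbb N}W$ and the constant sequences in $H$. That group is $\Gamma$. \done

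\subsection{Proof of Theorem \ref{A}}
Let $H_1$ be a perfect icc hyperbolic group with property (T), as in the proof of Proposition \ref{exist}. Let it act trivially on $K_1=\langle z\rangle\cong\mathbb Z/2\mathbb Z$. Then $\mathrm H^1(H_1,K_1)=0$.

By \cite[Theorem 1.1]{OW07}, there is a torsion free hyperbolic group $H_2$ with an infinite property (T) subgroup of index two. So $H_2$ is icc and has property (T). Let $\epsilon:H_2\to\mathbb Z/2\mathbb Z$ be the quotient map. Choose an odd prime $q$ that does not divide the order of the abelianization of $\ker\epsilon$. Let $h\in H_2$ act on $K_2=\mathbb Z/q\mathbb Z$ by the sign $(-1)^{\epsilon(h)}$. Restriction embeds $\mathrm H^1(H_2,K_2)$ into $\operatorname{Hom}(\ker\epsilon,K_2)=0$.

Proposition \ref{exist} gives groups $\Gamma_i=\Gamma(W^{(i)},H_i)$ in Class $\mathcal S$. They are icc and W$^*$-superrigid by Theorem \ref{B}.

Put $N_i=\bigoplus_{\mathbb N}W^{(i)}$ and $N=N_1\times N_2$, and write $\Gamma_1\times\Gamma_2=N\rtimes_\alpha(H_1\times H_2)$. Let $\zeta\in\operatorname{Aut}(N)$ conjugate every coordinate of $N_1$ by $z$ and fix $N_2$. It commutes with $\alpha$. Define
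\[
\Lambda=N\rtimes_{\alpha'}(H_1\times H_2),\qquad\alpha'_{(h_1,h_2)}=\zeta^{\epsilon(h_2)}\alpha_{(h_1,h_2)} .
\]

{\bf The factors are isomorphic.}
Partition $\mathbb N$ into infinite sets $I_1,I_2,\dots$. The Fourier transform identifies $L(\bigoplus_{I_k}K_2)\subset L(N_2)$ with $L^\infty((\mathbb Z/q\mathbb Z)^{I_k})$, and $h\in H_2$ acts by $x\mapsto(-1)^{\epsilon(h)}x$. Put $s_k(x)=1$ if the first non-zero coordinate of $x$ lies in $\{1,\dots,(q-1)/2\}$, and $s_k(x)=-1$ otherwise. This function is odd almost everywhere.

Let $z_k$ be the unitary $u_z$ in the $k$-th coordinate of $N_1$, and put
\[
c_k=\frac{1+z_k}2\otimes1+\frac{1-z_k}2\otimes s_k .
\]
This is a self-adjoint unitary that commutes with $z_k$, and
$\alpha_{(h_1,h_2)}(c_k)=z_k^{\epsilon(h_2)}c_k$.
It belongs to the $k$-th factor of the $\alpha$-invariant decomposition
\[
L(N)=\overline{\bigotimes_{k\ge1}}\ \Big(L(W^{(1)})\ot L\big(\textstyle\bigoplus_{I_k}W^{(2)}\big)\Big).
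\]
So $\Phi=\bigotimes_k\Ad c_k$ is an automorphism of $L(N)$. On the $k$-th factor,
\[
\Phi\alpha_h\Phi^{-1}=\Ad\big(c_k\alpha_h(c_k)^*\big)\circ\alpha_h=\alpha'_h\qquad(h\in H_1\times H_2).
\]
The two actions on $L(N)$ are conjugate. Hence $L(\Gamma_1\times\Gamma_2)\cong L(\Lambda)$.

{\bf The groups are not isomorphic.}
In both groups the coordinate subgroups are direct factors, and $N$ has trivial centralizer. They are indecomposable by Lemma \ref{orbits}. In a group with trivial center, two indecomposable direct factors either commute or coincide. So the coordinate subgroups are exactly the non-trivial indecomposable direct factors. An isomorphism $\Lambda\to\Gamma_1\times\Gamma_2$ would therefore match up the coordinate subgroups and preserve $N$.

In $\Lambda$, the subgroup $H_1\times H_2$ is a finitely generated complement of $N$. On infinitely many coordinate subgroups it induces the automorphism group $H_1\times\langle z\rangle$, which has non-trivial center. In $\Gamma_1\times\Gamma_2$, the generators of a finitely generated complement are eventually constant sequences. On all but finitely many coordinate subgroups, such a complement induces $H_1$ or $H_2$, and these have trivial center. So no isomorphism exists. \done

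\subsection{Proof of Theorem \ref{C}}
Choose primes $p_n\ge11$ so that the groups $K_n=K_{p_n}$ of Proposition \ref{finite} satisfy
\begin{equation}\label{growth}
(p_n-1)/2\ge2|K_1|\cdots|K_{n-1}| .
\end{equation}
Write $\kappa_n=\kappa_{p_n}$. Let $F_n$ be the free group on letters $(y_{n,g})_{g\in\Sigma}$, and define
\[
N_0=1,\qquad N_n=(N_{n-1}\times K_n)*F_n,\qquad N=\bigcup_nN_n .
\]
The group $N$ is icc and contains $\mathcal K=\bigoplus_nK_n$.

There are two commuting actions $\sigma,\alpha$ of $\Sigma$ on $N$. The automorphism $\sigma_g$ fixes $\mathcal K$ and sends $y_{n,g'}$ to $y_{n,gg'}$. The automorphism $\alpha_g$ acts on $N_n$ as conjugation by $\kappa_1(g)\cdots\kappa_n(g)$. Put
\[
\Gamma=N\rtimes_{\sigma\alpha}\Sigma,\qquad\Lambda_k=N^k\rtimes\Sigma^k,
\]
where $(g_1,\dots,g_k)$ acts on the $i$-th copy of $N$ by $\sigma_{g_i}\alpha_{g_{i-1}}$, with indices modulo $k$. These are extensions of icc groups by icc groups, so they are icc.

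{\bf The isomorphism.}
Let $z_n\in\mathbb C[K_n]$ be the central projection of the representation in Proposition \ref{finite}(1), so that $z_n\mathbb C[K_n]=\mathbb M_{d_n}(\mathbb C)$. The projection $z=\prod_nz_n$ is fixed by $\sigma$ and $\alpha$, and its trace is $\prod_n(1-p_n^{-2})>0$. Put
\[
R=zL(\mathcal K)=\overline{\bigotimes_n}\,\mathbb M_{d_n}(\mathbb C).
\]

The corner of $L(N_n)$ by $z_1\cdots z_n$ is the tensor product of $\mathbb M_{d_1\cdots d_n}(\mathbb C)$ and its relative commutant $P_n$. Since $N_n$ commutes with $K_m$ for $m>n$, the algebra $zP_n$ commutes with $R$. It is also fixed pointwise by $\alpha$. It follows that
\[
zL(N)z=P\ot R,\qquad P=\bigvee_nzP_n,
\]
where $\sigma$ acts only on $P$ and $\alpha$ acts only on $R$.

Thus $zL(\Gamma)z=(P\ot R)\rtimes\Sigma$. The corner of $L(\Lambda_k)$ by $z^{\otimes k}$ is $(P\ot R)^{\bar\otimes k}\rtimes\Sigma^k$. Here the $i$-th copy of $\Sigma$ acts on the $i$-th copy of $P$ and on the $(i+1)$-th copy of $R$. Permuting the copies of $R$ cyclically identifies this corner with $(zL(\Gamma)z)^{\bar\otimes k}$. So $L(\Lambda_k)$ and $L(\Gamma^k)$ have isomorphic corners of the same trace, and they are isomorphic.

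{\bf Fullness.}
We first show that $\alpha$ has spectral gap on $L^2(R)\ominus\mathbb C1$. This space is a direct sum of representations $\varrho'\otimes\varrho$, where $\varrho$ is a non-trivial irreducible representation of some $K_n$ and $\varrho'$ factors through $K_1\times\dots\times K_{n-1}$. By \eqref{growth} and Proposition \ref{finite}(3), we may take $\dim\varrho'\le\frac12\dim\varrho$.

View a unit vector of $\varrho'\otimes\varrho$ as a Hilbert--Schmidt operator $T$ with values in the space of $\varrho$. Then $\xi=(TT^*)^{1/2}$ is a unit vector of $\varrho\otimes\bar\varrho$, of rank at most $\frac12\dim\varrho$. So its component along the identity has squared norm at most $1/2$. Proposition \ref{finite}(2) and the Powers--St{\o}rmer inequality give
\[
\frac c2\le\sum_{s\in S}\|s\xi-\xi\|^2\le2\sum_{s\in S}\|sT-T\| .
\]
This bound is uniform over the summands, which proves the spectral gap.

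Next, the conjugation action of $\Sigma$ on $\Gamma\setminus\mathcal K$ has cyclic stabilizers. Outside $N$ this follows by projecting to $\Sigma$. For $\nu\in N\setminus\mathcal K$, consider the letters $y_{n,g}$ such that the retraction killing that letter changes $\nu$. They form a finite non-empty set. This set is unchanged by $\alpha$ and translated by $\sigma$, so the stabilizer of $\nu$ is trivial. As $\Sigma$ is non-amenable, it has spectral gap on $\ell^2(\Gamma\setminus\mathcal K)$.

Let $(x_j)$ be a bounded central sequence in $L(\Gamma)$. The two gaps give $\|x_j-E_{L(\mathcal K)}(x_j)\|_2\to0$, and then $\|zx_j-t_jz\|_2\to0$ for some scalars $t_j$. Since $L(\Gamma)$ is a factor, $1$ is a finite sum of elements $aza^*$. Hence $\|x_j-t_j1\|_2\to0$, and $L(\Gamma)$ is full. Tensor products of full II$_1$ factors are full \cite{Co76}, so $L(\Gamma^k)$ is full.

{\bf Indecomposability.}
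Suppose that $G=G_1\times G_2$ has finite index in $\Lambda_k$, with $G_1$ and $G_2$ non-trivial. Let $N'_i$ be the intersection of $G$ with the $i$-th copy of $N$.

In a finite index subgroup of the free product $N_n$, two non-trivial normal subgroups never commute. The same is therefore true in $N'_i$. So one of $G_1,G_2$ meets $N'_i$ trivially, and hence centralizes it.

Suppose that $\lambda\in\Lambda_k$, with image $(g_1,\dots,g_k)\in\Sigma^k$, centralizes $N'_i$. The group $N'_i$ contains a non-trivial power of $y_{1,e}$, and the letters are independent in the abelianization of $N$. So $g_i=1$. For large $n$, the group $K_n$ is contained in $N'_i$, has trivial center, and commutes with the $N$-components of $\lambda$. So $\kappa_n(g_{i-1})=1$ for large $n$.

In particular, since $N$ is icc, only the identity centralizes all the $N'_i$. Thus neither $G_1$ nor $G_2$ centralizes all of them. It follows that for some $i$, the group $G_1$ centralizes $N'_i$ and $G_2$ centralizes $N'_{i+1}$. Then every element of $G$ satisfies $\kappa_n(g_i)=1$ for large $n$.

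The $i$-th projection of $G$ has finite index in $\Sigma$, so it is finitely generated. It is therefore contained in $\ker\kappa_n$ for all large $n$. This is impossible, because $\kappa_n$ is onto and $|K_n|\to\infty$. \done

\end{document}
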